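\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}
\newcommand{\step}[1]{\begin{center}\fbox{\bf #1}\end{center}}

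\title[HMS for genus 2 curves and hypersurfaces in abelian varieties]{Homological mirror symmetry for genus 2 curves and hypersurfaces in abelian varieties: the full equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cannizzo proved mirror symmetry on cohomology between the powers of the canonical bundle of a genus 2 curve and certain U-shaped Lagrangians in its Landau--Ginzburg mirror $(Y,v_0)$. Azam--Cannizzo--Lee--Liu extended this to theta divisors. We prove the full homological mirror symmetry statement for these mirror pairs over the Novikov field. The derived category of coherent sheaves is $A_\infty$-equivalent to the split-closed Fukaya--Seidel category of all tautologically unobstructed admissible Lagrangians in $(Y,v_0)$. In particular, the U-shaped Lagrangians split-generate. The result holds for tropically smooth hypersurfaces in abelian varieties of any dimension $n\geq2$ and any polarization type.
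\end{abstract}

\maketitle
\tableofcontents

\section{Context and main result}

\subsection{Context}
For a variety of general type, homological mirror symmetry (HMS) \cite{Ko} predicts that coherent sheaves correspond to Lagrangians in a Landau--Ginzburg model. Following a suggestion of Seidel, Abouzaid--Auroux--Katzarkov \cite[\S10]{AAK} proposed such a model $(Y,v_0)$ for a hypersurface $H$ in an abelian variety $V$. It is a degeneration of the torus $V^\vee$ mirror to $V$. It is not exact, and its critical points are not isolated.

Cannizzo \cite{Can} treated a one-parameter family of genus 2 curves. She matched the powers of the canonical bundle with U-shaped Lagrangians $L_k\subset Y$, at the level of Floer cohomology and its product. Azam--Cannizzo--Lee--Liu \cite[Theorem 1.8]{ACLL2} recently proved the analogous statement for generic theta divisors in all dimensions. Their theorem is also cohomological, and concerns U-shaped Lagrangians with affine fibers.

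Two steps separate these results from the conjecture. One must match the $A_\infty$-structures, so that the functor is defined on all of $D^bCoh(H)$. One must also show that the $L_k$ split-generate all other admissible Lagrangians. This paper carries out both steps.

\subsection{Main result}
Let $\Lambda$ be the Novikov field over $\C$ in the variable $\tau$, with valuation $\val$ and valuation ring $\Lambda_0$. Fix a lattice $\Gamma\subset\R^n$, a positive definite symmetric real matrix $\la$ with $\la\Gamma\subset\Z^n$, and a matrix $b$ over $\Lambda_0$ such that $\la b$ is symmetric. For $\xi\in\R^n$ put
\[
\psi(\xi)=\tfrac12\langle\xi,\la\xi\rangle,\quad
\psi_b(\xi)=\tfrac12\langle b\xi,\la\xi\rangle,\quad
Q(\xi)=\tau^{\psi(\xi)}e^{\psi_b(\xi)},\quad
\mathbf e(\xi)=\big(\tau^{\xi_j}e^{(b\xi)_j}\big)_{j=1}^n .
\]
Then $V=(\Lambda^*)^n/\mathbf e(\Gamma)$ is an abelian variety. It has an ample line bundle $\cL$ such that the sections of $\cL^k$ are the convergent Laurent series with
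\[
s(\mathbf e(\gamma)x)=\big(Q(\gamma)x^{\la\gamma}\big)^{-k}s(x),\qquad\gamma\in\Gamma;
\]
see \cite[Chapter 6]{FvdP}. Every polarization type occurs. Every totally degenerate principally polarized abelian variety over $\Lambda$ has this form with $\la\Gamma=\Z^n$, as one sees by taking logarithms of its periods.

\begin{definition}\label{def:trop}
Let $s=\sum_{m\in\Z^n}c_mx^{-m}$ be a nonzero section of $\cL$, and let $\nu(m)=\val(c_m)$. Its \emph{tropicalization} is
\[
\varphi(\xi)=\max_m\big(\langle m,\xi\rangle-\nu(m)\big).
\]
We call $H=s^{-1}(0)$ \emph{tropically smooth} if the subdivision of $\R^n$ induced by $\nu$ consists of lattice simplices of volume $1/n!$.
\end{definition}

The function $\varphi-\psi$ is always $\Gamma$-periodic. Tropical smoothness is the condition for the mirror $Y$ to be smooth. It also implies that $H$ is smooth, since at each point the leading terms of $s$ have affinely independent exponents.

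\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $\iota:H\hookrightarrow V$ be a tropically smooth hypersurface. There is a B-field on $Y$ for which the following diagram commutes up to isomorphism, and both vertical arrows are $\Lambda$-linear $A_\infty$ quasi-equivalences.
\[
\begin{CD}
D^bCoh(V) @>{\iota^*}>> D^bCoh(H)\\
@V{\simeq}VV @VV{\simeq}V\\
D^\pi Fuk(V^\vee) @>{\cup}>> D^\pi FS(Y,v_0)
\end{CD}
\]
Here:
\begin{itemize}
\item $Y$ is the $\Gamma$-quotient of the toric manifold with moment polyhedron $\{\eta\geq\varphi(\xi)\}$, and $v_0:Y\to\C$ has general fiber $V^\vee=\R^n/\Gamma\times\R^n/\Z^n$;
\item $FS(Y,v_0)$ contains all graded, spin, tautologically unobstructed Lagrangians which are radial at infinity, with unitary local systems of any finite rank (Definitions \ref{def:brane} and \ref{def:adm});
\item $D^\pi$ denotes the split-closed triangulated envelope;
\item $\cup$ is parallel transport along a U-shaped arc, and $\cL^k|_H$ corresponds to the transport $L_k$ of the linear Lagrangian $\ell_k\subset V^\vee$.
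\end{itemize}
If $\cL$ is principal, then every B-field in the sense of Definition \ref{def:B} works. If in addition $b=0$, one can take the B-field to be zero.
\end{theorem}

\begin{cor}\label{cor:g2}
Let $\Sigma_2$ be a smooth genus 2 curve over $\Lambda$ whose stable reduction consists of two rational curves meeting in three points. Then $D^bCoh(\Sigma_2)\simeq D^\pi FS(Y,v_0)$.
\end{cor}

Indeed, $\Sigma_2$ is the theta divisor of its totally degenerate Jacobian. Here
\[
2\nu(m)=a_1m_1^2+a_2m_2^2+a_3(m_1+m_2)^2,
\]
where the $a_i>0$ are the edge lengths of the dual graph. The induced triangulation is cut out by the lines $m_1,m_2,m_1+m_2\in\Z$. The family in \cite{Can} is the case $a_1=a_2=a_3=1$, $b=0$.

\begin{remark}[Previous related work]
The closest results are those of \cite{Can,ACLL2}. For hypersurfaces in $(\C^*)^n$, Abouzaid--Auroux \cite{AA} obtain an embedding of the derived category. They leave generation open, and point out that it should follow from stop removal and the vanishing of the wrapped Fukaya category, once these are available for non-exact manifolds. Section \ref{sec:right} realizes that idea in our setting without constructing a wrapped category. Its filtration argument is in the style of Biran--Cornea \cite{BC}. Its degree argument is analogous to the vanishing of symplectic cohomology in the presence of a circle action; see \cite[\S9.5]{Gr}.

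Recovering a hypersurface from a monad by the Barr--Beck theorem is the method of Nadler \cite{Na} for $(\C^n,z_1\cdots z_n)$. The triangle in Proposition \ref{prop:cup} goes back to Seidel and Abouzaid--Ganatra; see \cite[\S1.3]{AA}. Versions of the left arrow are in \cite{Fu,KS,AbSm,Ab,ACLL1}. We include a proof because we need generation in the presence of B-fields and local systems. Seidel \cite{Se2} proved HMS with the genus 2 curve on the symplectic side.
\end{remark}

\begin{remark}[Scope and future directions]
In \cite{Can,ACLL2} the parameter is a number. Here $\tau$ is formal, and we do not prove convergence of polygon counts for arbitrary Lagrangians. As in \cite{AA,Ab}, our objects bound no holomorphic discs, so classical transversality suffices. We do not treat objects which require bounding cochains, for which one would need foundations such as \cite{AFOOO}. Nor do we treat singular $Y$.
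\end{remark}

\subsection{Structure of the paper}
{\bf Section \ref{sec:left}} proves that the left arrow is an equivalence. {\bf Section \ref{sec:Y}} constructs $Y$ together with a Hamiltonian $h$, which makes the fibration flat at infinity and whose flow raises phases linearly. {\bf Section \ref{sec:FS}} defines the Fukaya--Seidel category. {\bf Section \ref{sec:diff}} shows that the differential between U-shaped Lagrangians is given by the equation of $H$; no Gromov--Witten invariant has to be evaluated. {\bf Section \ref{sec:right}} deduces the $A_\infty$-embedding and proves generation.

\section{Left arrow of main theorem: the equivalence for $V$}\label{sec:left}

\subsection{The symplectic side}
Let $(M,\omega)$ be a symplectic manifold with a trivialized canonical bundle and a closed form $B\in\Omega^2(M)\otimes_\R\Lambda_0$.

\begin{definition}\label{def:brane}
A \emph{brane} is a properly embedded, graded, spin Lagrangian $L\subset M$ with the following data.
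\begin{enumerate}
\item A tame almost complex structure $J_L$ such that no nonconstant $J_L$-holomorphic disc has boundary on $L$, and no nonconstant $J_L$-holomorphic sphere meets $L$.
\item A twisted unitary local system $E$. This consists of free $\Lambda_0$-modules of finite positive rank at the points of $L$, with parallel transport along paths, such that the holonomy around any disc $D\to L$ is $\exp(-\int_DB)$.
\end{enumerate}
\end{definition}

We use the Floer complexes, perturbation data and signs of \cite[\S\S8--12]{Se1}. The almost complex structure equals $J_L$ along a boundary component labelled $L$. A polygon $u$ is weighted by $\tau^{\int u^*\omega}\exp(\int u^*B)$ and by parallel transport along its boundary. Condition (1) excludes boundary bubbling. Since $c_1=0$, interior sphere bubbling has codimension two for generic domain-dependent data \cite{HS}. As in \cite{AbSe}, we allow perturbations which decay superexponentially along the strip-like ends. Thus a solution can be made regular by varying the data in any open subset of $M$ which it meets.

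We will twice use the following observation about signs. A Cauchy--Riemann operator of index zero on a line bundle over a disc with boundary punctures is invertible \cite[\S11]{Se1}. Its determinant line is therefore canonically trivial, compatibly with gluing, and such a summand of a linearized operator contributes no sign.

For closed $M$ of dimension $2n$ we use these standard properties.
\begin{itemize}
\item[(F1)] $HF^*(\ell,\ell)\cong H^*(\ell;\End E\otimes\Lambda)$. In degree zero this is a ring isomorphism.
\item[(F2)] If $\ell'$ is connected and has rank one, then the product
\[
HF^{n-k}(\ell,\ell')\otimes HF^k(\ell',\ell)\to HF^n(\ell',\ell')\cong\Lambda
\]
is a perfect pairing.
\item[(F3)] Floer cohomology of product branes satisfies the K\"unneth formula.
\end{itemize}

Now take $V^\vee=\R^n_\xi/\Gamma\times\R^n_\theta/\Z^n$, with $\omega=d\xi\wedge d\theta$ and $B=d(b\xi)\wedge d\theta$. Trivialize the canonical bundle so that the tori $\{\xi=\mathrm{const}\}$ have phase zero. Define
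\[
\ell_k=\{\theta=-k\la\xi\},\qquad t_x=\{\xi\}\times\R^n/\Z^n\quad\text{for }x=\mathbf e(\xi)e^w,\ w\in\Lambda_0^n .
\]
Both $\omega$ and $B$ vanish on these tori, and they bound no discs for any almost complex structure. Give $\ell_k$ the trivial local system. On $t_x$, transport along a path with displacement $\theta$ is $e^{\langle w,\theta\rangle}$. Use the translation-invariant spin structures, and grade $\ell_k$ so that $CF^*(\ell_k,t_x)$ lies in degree zero.

For $k=j-i>0$, the complex $CF^*(\ell_i,\ell_j)$ lies in degree zero. It has a basis of points $p_{a,k}$, indexed by their $\xi$-coordinates $a\in(k\la)^{-1}\Z^n/\Gamma$.

\subsection{The complex side}
The space $S_k=H^0(V,\cL^k)$ has the basis
\[
s_{a,k}=\sum_{p\in a+\Gamma}Q(p)^kx^{-k\la p},\qquad a\in(k\la)^{-1}\Z^n/\Gamma .
\]
For a smooth projective variety $X$ we use the following results. Here $QCoh$ denotes the derived dg category.
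\begin{itemize}
\item[(A1)] The powers of an ample line bundle split-generate $D^bCoh(X)$ \cite[Theorem 4]{Or}.
\item[(A2)] If $D^bCoh(X)$ is a full triangulated subcategory of a category with finite-dimensional $\Hom^*$ spaces, then its inclusion has both adjoints \cite{BvdB}.
\item[(A3)] An object $E$ of $QCoh(X)$ is in $D^bCoh(X)$ if $\Hom^*(G,E)$ is finite-dimensional for a split-generator $G$ of $D^bCoh(X)$ \cite[Lemma 2.8]{TV}.
\item[(A4)] The continuous $\Lambda$-linear endofunctors of $QCoh(X)$ form the category $QCoh(X\times X)$ of integral kernels \cite{To}.
\end{itemize}

\subsection{The equivalence}
The first lemma is the usual theta function computation \cite{Fu,Can,ACLL1}.

\begin{lemma}\label{lem:theta}
There are generators $e_i\in HF^0(\ell_i,t_x)$ such that $e_j\cdot p_{a,j-i}=s_{a,j-i}(x)\,e_i$. The isomorphisms $HF^0(\ell_i,\ell_j)\to S_{j-i}$ given by $p_{a,k}\mapsto s_{a,k}$, for $i<j$, respect products.
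\end{lemma}

\begin{proof}
Use the complex coordinates $\la^{1/2}\xi+\sqrt{-1}\,\la^{-1/2}\theta$ on the universal cover. All three Lagrangians lift to products of lines. So there is exactly one holomorphic triangle for each $p\in a+\Gamma$. Its linearization is a sum of index zero operators on line bundles, so it is regular and counts positively.

Put $k=j-i$. The integrals of $\omega$ and $B$ over the triangle are $k\psi(p-\xi)$ and $k\psi_b(p-\xi)$. Its side on $t_x$ has displacement $k\la(\xi-p)$. The total weight is
\[
\sum_{p\in a+\Gamma}Q(p-\xi)^ke^{k\langle w,\la(\xi-p)\rangle}=\kappa^ks_{a,k}(x),\qquad\kappa=Q(\xi)e^{\langle w,\la\xi\rangle}.
\]
Let $e_i$ be $\kappa^{-i}$ times the intersection point. The second assertion follows from associativity, because a section is determined by its values.
\end{proof}

\begin{prop}\label{prop:torus}
There is a quasi-equivalence $\Psi:D^\pi Fuk(V^\vee)\to D^bCoh(V)$ which sends $\ell_k$ to $\cL^k$, $t_x$ to $\cO_x$, and $p_{a,k}$ to $s_{a,k}$.
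\end{prop}

\begin{proof}\mbox{}
\step{The functor}
The directed $A_\infty$-category on the $\ell_k$ has morphisms only in degree zero. By Lemma \ref{lem:theta}, its derived category of modules is that of graded modules over $S=\bigoplus_{k\geq0}S_k$. Send $K$ to the module $\bigoplus_kCF^*(\ell_{-k},K)$, and then sheafify on $V=\operatorname{Proj}S$. This defines an $A_\infty$-functor $\Psi$ to $QCoh(V)$.

Sheafification is exact and depends only on large $k$. Lemma \ref{lem:theta} therefore gives the stated values of $\Psi$, and shows that $\Psi(e_i)\neq0$.

\step{Full faithfulness on the $\ell_k$}
Lemma \ref{lem:theta} also holds for $w\in(\Lambda_0[\eps]/\eps^2)^n$. The resulting rank two brane is an extension of $t_x$ by itself. Its image under $\Psi$ is the structure sheaf of the corresponding tangent vector at $x$. The classes of these extensions span $\Ext^1(\cO_x,\cO_x)$, which generates $\Ext^*(\cO_x,\cO_x)$. Hence $\Psi$ is nonzero on the line $HF^n(t_x,t_x)$.

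Let $e_i^*$ generate $HF^n(t_x,\ell_i)$. By (F2), $e_ie_i^*\neq0$, so $\Psi(e_i^*)\neq0$. Serre duality gives $\Psi(e_i^*)\Psi(e_i)\neq0$. Thus $\Psi$ is nonzero on $HF^n(\ell_i,\ell_i)$. By (F2) again, $\Psi$ is injective on every $HF^*(\ell_i,\ell_j)$. The source and target both have dimension $|j-i|^n[\Z^n:\la\Gamma]$ if $i\neq j$, and $2^n$ if $i=j$. By (A1), $\Psi$ identifies the subcategory $\cA$ split-generated by the $\ell_k$ with $D^bCoh(V)$.

\step{A dichotomy}
This step is a form of Bridgeland's indecomposability argument \cite{Br}. Let $\ell$ be a connected brane with $E\otimes\Lambda$ indecomposable. We claim that either $\ell\in\cA$, or $HF^*(\ell_k,\ell)=0$ for all $k$.

The adjoints in (A2) give morphisms $A\to\ell\to A'$ with $A,A'\in\cA$. Call the composite $f$. The pairing
\[
\Hom^{n-j}(A',\ell_k)\otimes\Hom^j(\ell_k,A)\to HF^n(\ell_k,\ell_k),\qquad\beta\otimes\alpha\mapsto\beta f\alpha,
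\]
is the pairing (F2) for $\ell$ and $\ell_k$, so it is perfect. By Serre duality in $\cA$, the map $f$ induces isomorphisms $\Hom^*(\ell_k,A)\to\Hom^*(\ell_k,A')$ for all $k$. So $f$ is an isomorphism, and $A$ is a summand of $\ell$. By (F1), $HF^0(\ell,\ell)$ has no nontrivial idempotents. Hence $A\cong\ell$ or $A=0$.

\step{Generation}
As in \cite{AbSm}, we use the diagonal. Reverse the signs of $\omega$ and $B$ on the first factor of $V^\vee\times V^\vee$. After $\theta\mapsto-\theta$ on that factor, this is the torus associated with $(\Gamma\oplus\Gamma,\la\oplus\la,b\oplus b)$. The preceding steps apply to it, with linear Lagrangians $\ell_{-k}\times\ell_k$. The diagonal $\mathsf D$ is an affine brane. It meets $\ell_{-1}\times\ell_1$ transversely in a nonempty set of points of equal degree. By the dichotomy, the $\ell_{-k}\times\ell_k$ split-generate $\mathsf D$.

Suppose that $HF^*(\ell_k,\ell)=0$ for all $k$. By (F3), $HF^*(\mathsf D,\bar\ell\times\ell)=0$ for any brane $\bar\ell$ in the first factor. Take $\bar\ell$ to be $\ell$ with $-J_\ell$ and the dual local system. Then $\mathsf D$ meets $\bar\ell\times\ell$ cleanly along $\ell$. A strip between them unfolds to a $J_\ell$-holomorphic disc on $\ell$, so it is constant. Up to shift, their Floer cohomology is thus the cohomology of $\ell$ with coefficients in $\End E\otimes\Lambda$, possibly twisted by a local system of signs. We can absorb this twist into $\bar\ell$. The group is then nonzero, which is a contradiction.

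So all connected branes with indecomposable local system lie in $\cA$. Every brane is a finite sum of these, because a summand of $E\otimes\Lambda$ inherits a parallel $\Lambda_0$-lattice.
\end{proof}

\section{Construction of the symplectic fibration $(Y,v_0)$}\label{sec:Y}

\subsection{The definition of $(Y,v_0)$}
Let $\Delta=\{(\xi,\eta)\mid\eta\geq\varphi(\xi)\}$. For each $m\in\Z^n$ it has a facet $\Delta_m$ on which $\eta-\langle m,\xi\rangle=-\nu(m)$. By tropical smoothness, the normals $(-m,1)$ at each vertex form a basis of $\Z^{n+1}$. Let $\tilde Y$ be the associated toric symplectic manifold. It has angle coordinates $(\alpha,\vt)\in T^{n+1}=\R^{n+1}/\Z^{n+1}$, and
\[
\omega=d\xi\wedge d\alpha+d\eta\wedge d\vt .
\]
The group $\Gamma$ acts freely, properly and symplectically by
\[
\gamma\cdot(\xi,\eta,\alpha,\vt)=\big(\xi+\gamma,\ \eta+\langle\la\gamma,\xi\rangle+\psi(\gamma),\ \alpha-\vt\la\gamma,\ \vt\big).
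\]
Put $Y=\tilde Y/\Gamma$. The function
\begin{equation}\label{eq:h}
h=\eta-\psi(\xi)
\end{equation}
descends to a smooth proper function on $Y$.

Set $v_0=f(\xi,\eta)e^{2\pi i\vt}$. Here $f\geq0$ is a continuous $\Gamma$-invariant function on $\Delta$ which vanishes exactly on the boundary. In the interior it is smooth with $\partial_\eta f>0$. We require that $f=\sqrt{h/\pi}$ wherever $f\geq R_0$, for some $R_0>0$. Near $\partial\Delta$ one can take $f$ to be the modulus of the toric monomial of weight $(0,\dots,0,1)$. Then $\{|v_0|<\eps\}$ is the model of \cite{Can,ACLL2}, and $Y$ is its completion; see Remark \ref{rem:compare}. The category defined below does not involve the values of $f$ on $\{f<R_0\}$.

\subsection{Monodromy}
Lift $\vt$ to $\R$ and put $\theta=\alpha+\vt\la\xi$. This coordinate is $\Gamma$-invariant, and the symmetry of $\la$ gives
\[
\omega=d\xi\wedge d\theta+dh\wedge d\vt .
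\]
So over $\{|w|\geq R_0\}\subset\C$ the fibration is locally the symplectic product $V^\vee\times\C$. We call this region the \emph{flat end}. The counterclockwise monodromy is $\Phi(\xi,\theta)=(\xi,\theta-\la\xi)$. It preserves $d(b\xi)\wedge d\theta$ and the gradings of the $t_x$. As branes,
\begin{equation}\label{eq:mon}
\Phi\ell_k\cong\ell_{k+1},\qquad\Phi t_x\cong t_x .
\end{equation}

\subsection{The B-field}
\begin{definition}\label{def:B}
A \emph{B-field} on $Y$ is a closed form in $\Omega^2(Y)\otimes\Lambda_0$ which equals $d(b\xi)\wedge d\theta$ on the flat end.
\end{definition}

The components $D_a$ of $v_0^{-1}(0)$ are indexed by $a\in\la^{-1}\Z^n/\Gamma$. The facet $\Delta_m$ corresponds to $a=\la^{-1}m$.

\begin{lemma}\label{lem:B}
B-fields exist. There are also closed real forms $\delta_a$, vanishing on the flat end and Poincar\'e dual to $D_a$, with the following property. For small real $\eps_a$, the manifold $(Y,\omega+\sum\eps_a\delta_a)$ is symplectomorphic to the one built from $\nu(m)+\eps_{\la^{-1}m}$, by a map which is the identity on the flat end.
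\end{lemma}

\begin{proof}
Let $(\beta,\beta_0)$ be a smooth function on $\Delta$ with $n+1$ components. If $\beta_0-\langle m,\beta\rangle$ is constant on each $\Delta_m$, then $d\beta\wedge d\alpha+d\beta_0\wedge d\vt$ extends smoothly to $\tilde Y$. Indeed, in a toric chart it is a sum of terms $d(g_j|z_j|^2d\arg z_j)$ with $g_j$ smooth. Impose the conditions
\begin{align*}
(\beta,\beta_0)\circ\gamma&=\big(\beta+b\gamma,\ \beta_0+\langle\la\gamma,\beta\rangle+\psi_b(\gamma)\big)&&\text{for }\gamma\in\Gamma,\\
\beta_0-\langle m,\beta\rangle&=-\psi_b(\la^{-1}m)&&\text{on }\Delta_m,\\
(\beta,\beta_0)&=(b\xi,\psi_b(\xi))&&\text{on the flat end}.
\end{align*}
The last two are invariant under the action in the first, because $\la b$ is symmetric. The conditions are affine and locally solvable, so a partition of unity on $\Delta/\Gamma$ gives a solution. The resulting form is a B-field.

For $\delta_a$, set $b=0$ in these conditions, and change the constant on the facets belonging to $D_a$ to $-1$. Call the solution $\beta^a:\Delta\to\R^{n+1}$. By Stokes' theorem, the integral of $\delta_a$ over a surface with boundary in the flat end is its intersection number with $D_a$. For small $\eps$, the map $\mathrm{id}+\sum\eps_a\beta^a$ is an equivariant diffeomorphism from $\Delta$ to the deformed polyhedron. Together with the identity on angles, it gives the symplectomorphism.
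\end{proof}

\subsection{The grading}
Choose a compatible almost complex structure on $\tilde Y$ which is invariant under the proper action of $T^{n+1}\rtimes\Gamma$ and makes $v_0$ holomorphic on the flat end. On that end let $\Omega=\Omega_{V^\vee}\wedge dv_0$, where the fiberwise volume form is normalized by $\Omega_{V^\vee}(\partial_{\theta_1},\dots,\partial_{\theta_n})=1$. The torus acts on $\Omega$ by the character $e^{2\pi i\vt}$.

Each circle $(-m,1)$ has weight one for this character. It also has weight one on the determinant of the tangent space along its fixed divisor. So the canonical bundle, twisted by this character, descends to $\Delta/\Gamma$. That space deformation retracts to its end. Hence $\Omega$ extends to a nowhere vanishing, $\Gamma$-invariant volume form with the same character. We use it to grade $Y$. The \emph{phase} of a graded Lagrangian is the chosen lift of $\frac1\pi\arg\Omega$.

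Let $\phi_t$ be the Hamiltonian flow of $h$. On $\tilde Y$,
\[
\phi_t(y)=g_t(y)\cdot y,\qquad g_t(y)=t\,(-\la\xi(y),1)\in T^{n+1}.
\]
In particular $v_0\circ\phi_t=e^{2\pi it}v_0$.

\begin{lemma}\label{lem:phase}
Transport the grading of a Lagrangian $L$ along $\phi_t$. Then the phase of $\phi_tL$ at $\phi_t(y)$, minus the phase of $L$ at $y$, differs from $2t$ by at most $n+1$.
\end{lemma}

\begin{proof}
The derivative $d_y\phi_t$ is $1+tA_y$ followed by the derivative of the fixed torus element $g_t(y)$, where the endomorphism $A_y$ is independent of $t$. Evaluating $\Omega$ on the image of a basis of $T_yL$ therefore gives $e^{2\pi it}P(t)$. Here $P$ is a complex polynomial of degree at most $n+1$ with no real root. The argument of each linear factor of $P$ varies by at most $\pi$ along $\R$.
\end{proof}

\section{The Fukaya--Seidel category of $(Y,v_0)$}\label{sec:FS}

We use the localization construction of Abouzaid--Seidel, as do \cite{Can,AA,GPS}. We give the arguments which depend on the geometry of $Y$.

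\subsection{Objects and moduli spaces}
An almost complex structure is \emph{split} over $O\subset\C^*$ if, over $O$, it makes $v_0$ holomorphic and preserves the symplectic complement of the fibers. Perturbation data are \emph{split} over $O$ if their almost complex structures are split and their Hamiltonian vector fields are tangent to the fibers there.

\begin{definition}\label{def:adm}
A brane $L\subset Y$ is \emph{admissible} if, outside a compact set, $J_L$ is split and $v_0(L)$ lies in finitely many radial rays with angles $\vt\in(-\frac12,\frac12)$. An \emph{object} is an admissible brane together with a closed interval $I_L\subset(-\frac12,\frac12)$ containing these angles in its interior. We write $K>L$ if $\min I_K>\max I_L$.
\end{definition}

The part of $L$ over one ray is an \emph{end}. It is tangent to the characteristic direction $\partial_\eta$ of $\{\vt=\mathrm{const}\}$. So it is the product of the ray with a brane $\ell\subset V^\vee$.

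For each tuple of objects we use perturbation data which are split, with zero Hamiltonian term, outside a compact set. For a solution $u$, let $\partial u$ be the loop obtained by applying $v_0$ to its boundary and its asymptotic chords. Let $\deg_u(w)$ be the winding number of $\partial u$ around $w$. For a sphere, $\deg_u=0$.

\begin{lemma}\label{lem:deg}
Suppose that the data are split over an open set $O$ and that $v_0\circ u$ is not constant. For $w\in O\setminus\partial u$ we have $\deg_u(w)\geq0$, with strict inequality if $w$ is in the image. If $\deg_u=0$ almost everywhere on $O$, then $v_0\circ u$ misses $O$.
\end{lemma}

\begin{proof}
The map $v_0\circ u$ is holomorphic on each component of the preimage of $O$. It is not constant there, since otherwise that component would be open and closed. So preimages count positively. The last assertion follows from the open mapping theorem.
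\end{proof}

Suppose that $L$ is radial and $J_L$ is split over $|w|\geq R$, where $R\geq R_0$. Let $g_r$ be a smooth family of diffeomorphisms of $\R/\Z$ which is the identity for $r\leq R+1$ and is independent of $r$ for large $r$. The map $(r,\vt)\mapsto(r,g_r(\vt))$ lifts to $Y$ by flatness. The image of $L$ is a Lagrangian, which we call a \emph{bending} of $L$ beyond $R$. Transport the fiberwise part of $J_L$ by the same map.

A bending is again a brane. Indeed, the complement of the bent rays in $\{|w|>R\}$ has only unbounded components. By Lemma \ref{lem:deg}, a disc or sphere lies either in a fiber or over $|w|\leq R$. In both cases it comes from one for $L$. For the same reason, we may change the fiberwise part of $J_L$ freely over $|w|>R$ away from $v_0(L)$.

\begin{lemma}\label{lem:escape}
Let $u:S\to Y$ be a solution, possibly with moving boundary conditions, whose asymptotic chords lie in $\{|v_0|<R\}$. Suppose that near $|v_0|=R$ the data are split and the Lagrangians are radial. Suppose that further out the Lagrangians are radial or are bendings of radial ones. If the angles of their ends at radius $R$ do not increase along $\partial S$, then $|v_0\circ u|\leq R$.
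\end{lemma}

\begin{proof}
Otherwise, choose a generic $R'$ slightly larger than $R$ such that $S'=\{|v_0\circ u|\geq R'\}$ is a nonempty compact surface with corners. Since $d\vt$ is closed, $\int_{\partial S'}u^*d\vt=0$. Each arc of $S'\cap\partial S$ stays on one end. It contributes the change of the angle of that end at radius $R'$, which is nonpositive. The rest of $\partial S'$ is nonempty, and $|v_0\circ u|$ decreases there in the outward direction. By the Cauchy--Riemann equation for $\log(v_0\circ u)$, it contributes a negative amount. This is a contradiction.
\end{proof}

So Gromov compactness applies. We obtain a strictly unital $A_\infty$-category $\cD$ with $\hom(K,L)=CF^*(K,L)$ for $K>L$, with $\hom(L,L)=\Lambda$, and with all other morphism spaces zero.

\subsection{Localization and independence of choices}
An \emph{isotopy} is an exact isotopy of admissible branes $(L_t,J_{L_t})$, radial and split outside a fixed compact set, in which distinct ends keep distinct angles. It is \emph{nonnegative} if no end moves clockwise. Compactly supported Hamiltonian isotopies are examples, with $J_L$ pushed forward.

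For a nonnegative isotopy, use moving boundary conditions with $t$ decreasing along $\partial S$. As usual, the area is corrected by the boundary integral of a primitive of the flux. Lemma \ref{lem:escape} gives compactness. If the ends of $L_t$ avoid those of $K$, strips define continuation maps
\begin{equation}\label{eq:cont}
HF^*(L_0,K)\to HF^*(L_1,K),\qquad HF^*(K,L_1)\to HF^*(K,L_0).
\end{equation}
These respect concatenation and homotopy of nonnegative isotopies. If $L_1>L_0$, half-planes define a \emph{continuation element} in $HF^0(L_1,L_0)$. By gluing, multiplication by it gives \eqref{eq:cont}.

\begin{lemma}\label{lem:cont}
The maps \eqref{eq:cont} are isomorphisms.
\end{lemma}

\begin{proof}
If the angles are constant, the reversed isotopy is also nonnegative and gives an inverse. In general, choose diffeomorphisms $g_t$ of the circle carrying the angles of $L_0$ to those of $L_t$. Let $L_{s,t}$ be the bending of $L_t$, beyond a large radius $R$, which interpolates linearly from the identity to $g_sg_t^{-1}$. It has the angles of $L_s$, and $L_{t,t}=L_t$.

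Our isotopy is homotopic, through nonnegative ones, to $L_{s,0}$ followed by $L_{1,t}$. The second of these has constant angles. The first creates no new intersections with $K$. By Lemma \ref{lem:escape}, its continuation strips stay in $\{|v_0|\leq R\}$, where nothing moves. So it induces the identity on chains.
\end{proof}

\begin{definition}
The category $FS(Y,v_0)$ is the localization of $\cD$ at the continuation elements.
\end{definition}

\begin{lemma}\label{lem:loc}
For $K>L$, the map $HF^*(K,L)\to\Hom^*_{FS}(K,L)$ is an isomorphism. Isotopic objects are isomorphic in $FS(Y,v_0)$.
\end{lemma}

\begin{proof}
By bending, choose nonnegative isotopies $K=K^0<K^1<\cdots$ with intervals tending to $\frac12$. By Lemma \ref{lem:cont}, the module $\operatorname{hocolim}_j\hom_\cD(K^j,-)$ takes continuation elements to quasi-isomorphisms. Such a module is unchanged by localization \cite[\S3.1]{GPS}. Its localization is $\hom_{FS}(K,-)$, and its cohomology at $L<K$ is $HF^*(K,L)$.

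Given any isotopy $L_t$, bend it to an isotopy $L_t^*$ whose angles are constant and close to $\frac12$. Both $L_0$ and $L_1$ have nonnegative isotopies to $L_1^*$, so both are isomorphic to it.
\end{proof}

In particular, all $\Hom^*$ spaces in $D^\pi FS(Y,v_0)$ are finite-dimensional. Also, adjoining further copies of objects, with any regular consistent extension of the perturbation data, gives a quasi-equivalent category. We may therefore compute with special data. The same localization argument shows that $Fuk(V^\vee)$ is obtained from the directed category on pairs $(\ell,i)$, ordered by $i\in\Z_{\geq0}$, by inverting the unit classes $(\ell,i)\to(\ell,j)$ for $i>j$.

\subsection{U-shaped Lagrangians}
A \emph{U-shaped arc} $C\subset\{|w|>R_0\}$ is an embedded arc which comes in radially at angle $\vt^+$, runs counterclockwise, and leaves radially at the lifted angle $\vt^-+1$. Here $-\frac12<\vt^-<\vt^+<\frac12$. Let $\cup_C\ell$ be the transport along $C$ of a brane $\ell$, placed at $\vt=\frac12$.

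Equip it with an almost complex structure which is split near $C$, and whose fiberwise parts along $C$ admit no nonconstant discs on $\ell$. By Lemma \ref{lem:deg}, this is an admissible brane. Deforming the fiberwise structure to be parallel along $C$ is an isotopy. So is moving the arc, because the flux is then pulled back from $C$.

\begin{remark}\label{rem:compare}
Radial parallel transport over $\C^*$ is along $\partial_\eta$, so it preserves $\ell_k$. Shrinking $C$ towards the origin thus gives an isotopy from $L_k=\cup_C\ell_k$ to a U-shaped Lagrangian which is radial outside any given neighborhood of the central fiber. With split data outside that neighborhood, Lemma \ref{lem:escape} confines all polygons to it. So passing to the completion does not change the Floer theory of the U-shaped Lagrangians of \cite{Can}.
\end{remark}

\section{Computing the differential on $(Y,v_0)$}\label{sec:diff}

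Fix any B-field $B$ on $Y$.

\subsection{The cup functor}
\begin{prop}\label{prop:cup}
Transport along a U-shaped arc extends to an $A_\infty$-functor $\cup:Fuk(V^\vee)\to FS(Y,v_0)$. For all branes $\ell,\ell'$ there is an exact triangle of complexes
\[
CF^*(\Phi\ell,\ell')\longrightarrow\hom(\ell,\ell')\xrightarrow{\ \cup\ }\hom(\cup\ell,\cup\ell')\longrightarrow CF^*(\Phi\ell,\ell')[1].
\]
\end{prop}

\begin{proof}\mbox{}
\step{The arcs and the generators}
Choose strictly increasing functions $\vt_t^-<\vt_t^+$ of $t\geq0$ with values in $(-\frac18,\frac18)$, such that $\vt_i^+<\vt_{i+1}^-$ for integers $i$. Choose a strictly increasing $\sigma_t\in(0,1)$, and put $p=-3R_0$. Let $C_t$ consist of the curve
\[
\log|w|=\log|p|-\sigma_t(\vt-\tfrac12),\qquad\vt_t^+\leq\vt\leq\vt_t^-+1,
\]
and the outward rays from its endpoints, with the corners slightly rounded. Each $C_t$ meets the negative real axis only at $p$. For integers $i>j$, the arcs $C_i$ and $C_j$ meet at $p$ and at exactly one other point $q$, which lies on the outgoing ray of $C_i$.

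The phase of $C_j$ minus that of $C_i$ lies in $(-1,0)$ at $p$, and in $(-2,-1)$ at $q$. So these points have degrees $0$ and $-1$ in the base. At $q$, the arc $C_i$ has made one more turn than $C_j$.

Choose regular data for the directed category on the pairs $(\ell,i)$. Over a fixed small disc around $p$, use their product with the standard structure on $\C$. For each pair of objects, do the same near $q$ with a regular Floer datum for $(\Phi\ell,\ell')$. Choose the Hamiltonians for each pair so small that cutting them off creates no further chords. Elsewhere choose generic data. Then, as graded vector spaces,
\begin{equation}\label{eq:pq}
CF^*(\cup_{C_i}\ell,\cup_{C_j}\ell')=CF^*(\ell,\ell')\oplus CF^*(\Phi\ell,\ell')[1].
\end{equation}
The two summands lie over $p$ and $q$.

\step{Polygons with inputs over $p$}
Let $u$ be a polygon with all inputs over $p$ and output in \eqref{eq:pq}. We also allow $u$ to be a half-plane for the isotopy $\cup_{C_t}\ell$, $j\leq t\leq i$, with product data near $p$. We claim that $v_0\circ u\equiv p$.

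We compute $\deg_u$ at real points $w\neq p$ near $p$, by contracting each $C_t$ along itself to $p$. If the output is over $q$, then $\partial u$ becomes the loop from $q$ to $p$ along $C_i$ and back along $C_j$. This loop is clockwise. It has winding number $-1$ around $w>p$, contradicting Lemma \ref{lem:deg}.

So the output is over $p$, and $\deg_u(w)=0$ on both sides of $p$. Near the output, $\log(v_0\circ u/p)$ is holomorphic with boundary on two lines. If it is not zero, its leading term sweeps counterclockwise from a half-line of $C_i$ to a half-line of $C_j$. Since $\sigma_i>\sigma_j$, this sweep crosses the real axis. Then the image contains real points $w\neq p$ arbitrarily near $p$, again contradicting Lemma \ref{lem:deg}. Hence $v_0\circ u=p$ near the output, and so everywhere.

\step{Conclusion}
The linearized operator at such a $u$ is the sum of the fiber operator and an index zero operator on the normal line. So $u$ is regular, and has the same sign and weight as in the fiber. The inclusions of the first summands of \eqref{eq:pq} therefore form a strict $A_\infty$-functor between the directed categories. The half-plane case shows that it sends unit classes to continuation elements. It thus descends to the localizations.

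A strip with both ends over $q$ has degree zero, so it lies in the fiber over $q$ by Lemma \ref{lem:deg}. Hence the quotient complex in \eqref{eq:pq} is $CF^*(\Phi\ell,\ell')[1]$. Lemma \ref{lem:loc} gives the triangle.
\end{proof}

\subsection{The Lagrangians $\cup t_x$}
Let $\Pi\subset\R^n$ be the corner locus of $\varphi$.

\begin{lemma}\label{lem:displace}
If $\val(x)\notin\Pi$, then $\Hom^*(\cup\ell_0,\cup t_x)=0$.
\end{lemma}

\begin{proof}
Let $U$ be a small neighborhood of $\xi_0=\val(x)$ on which $\varphi$ is affine. Over $U$, the manifold $Y$ is the symplectic product $(U\times T^n)\times\C$, with last coordinate
\[
z=\sqrt{(\eta-\varphi(\xi))/\pi}\;e^{2\pi i\vt}.
\]
On the slice $\xi=\xi_0$, the function $v_0$ is a radial reparametrization of $z$. We may therefore regard $C_0$ and $C_1$ as arcs in the $z$-plane. Then $\cup_{C_0}t_x=\{\xi_0\}\times T^n\times C_0$.

Both ends of $C_0$ lie in the same component of $\C\setminus C_1$. Choose an embedded arc $C'$ in that component which agrees with $C_0$ at infinity. Both sides of $C'$ in the component have infinite area, so we can arrange that the signed area between $C_0$ and $C'$ is zero. A compactly supported Hamiltonian isotopy of the plane then takes $C_0$ to $C'$. Multiply its Hamiltonian by a cutoff function of $\xi$ which equals $1$ near $\xi_0$. The resulting isotopy of $Y$ displaces $\cup_{C_0}t_x$ from $\cup_{C_1}\ell_0$.
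\end{proof}

\subsection{The differential is a section of $\cL$}
By Proposition \ref{prop:torus}, we may regard $\cup$ as a functor on $D^bCoh(V)$. Let $\cU\subset D^\pi FS(Y,v_0)$ be the subcategory split-generated by its image. The extension $\cup:QCoh(V)\to\operatorname{Ind}\cU$ preserves compact objects, so it has a continuous right adjoint $\cap$. Let $\cK$ be the integral kernel of $\cap\cup$, and let $d:V\to V\times V$ be the diagonal. The $\Hom^*$ spaces in $\cU$ are finite-dimensional, so $\cK\in D^bCoh(V\times V)$ by (A3).

\begin{prop}\label{prop:kernel}
There is a nonzero section $s_B$ of $\cL$, with zero scheme $H_B$, such that the unit $d_*\cO_V\to\cK$ is isomorphic to the restriction $d_*\cO_V\to d_*\cO_{H_B}$. Moreover $s_B(x)\neq0$ whenever $\val(x)\notin\Pi$.
\end{prop}

\begin{proof}
Complete the unit to a triangle $\cN\to d_*\cO_V\to\cK$, and write $\cN$ also for the associated functor. Proposition \ref{prop:cup} gives isomorphisms of graded vector spaces
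\begin{equation}\label{eq:N}
\Hom^*(\Psi\ell,\cN\Psi\ell')\cong HF^*(\Phi\ell,\ell').
\end{equation}
We apply this three times, using \eqref{eq:mon}.

The pairs $(t_{x'},t_x)$ show that $\cN\cO_x$ is supported at $x$. The pair $(\ell_0,t_x)$ shows that its cohomology is $\Lambda$, in degree zero. So $\cN\cO_x\cong\cO_x$ for all $x$.

A bounded coherent complex on $V\times V$ whose derived restrictions to all $\{x\}\times V$ are sheaves is itself a sheaf, flat over the first factor \cite[Lemma 4.3]{Br}. The pushforward of $\cN$ to that factor is thus a line bundle $\mathcal M$. The functions on the scheme-theoretic support of $\cN$ embed in $\mathcal End(\mathcal M)=\cO_V$. So the support is the reduced diagonal, and $\cN=d_*\mathcal M$.

The pair $(\ell_0,\ell_1)$ gives $H^*(V,\mathcal M\otimes\cL)\cong HF^*(\ell_1,\ell_1)\cong H^*(T^n;\Lambda)$. By Serre duality, both $\mathcal M\otimes\cL$ and its inverse have nonzero sections. Hence $\mathcal M\cong\cL^{-1}$, and the map $\cN\to d_*\cO_V$ is a section $s_B$ of $\cL$.

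Finally, $\hom(\cup\ell_0,\cup t_x)$ is the cone of $s_B(x):\Lambda\to\Lambda$. By Lemma \ref{lem:displace}, $s_B(x)\neq0$ for $\val(x)\notin\Pi$. In particular $s_B\neq0$, so $\cK=d_*\cO_{H_B}$.
\end{proof}

If $\cL$ is principal, then $h^0(\cL)=1$, and we already have $H_B=H$ for every $B$. The next subsection is needed only for other polarizations.

\subsection{The mirror map}
We use the following fact about Laurent series.
\begin{itemize}
\item[(N)] If a Laurent series converges and has no zero on $\{\val(x)=\xi\}$, then exactly one of its terms has least valuation there.
\end{itemize}
Indeed, by the affinoid Nullstellensatz the series is a unit. Its leading part is then a unit of $\C[x_1^{\pm1},x_2^{\pm1},\dots]$, that is, a monomial.

\begin{lemma}\label{lem:val}
After rescaling $s_B$, its coefficient of $x^{-m}$ has valuation $\nu(m)$ for all $m$.
\end{lemma}

\begin{proof}
Let $\varphi_B$ be the tropicalization of $s_B$. By (N) and Proposition \ref{prop:kernel}, it is affine on the region where $\varphi$ has slope $m$. Call its slope there $g(m)$. If $[m,m']$ is an edge of the triangulation, the two regions share a wall. Continuity along the wall gives
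\[
g(m)-g(m')=\kappa_{mm'}(m-m')
\]
for some real $\kappa_{mm'}$. The three constants of a triangle are equal, by linear independence of two of its edges. Since $n\geq2$, any two edges are joined by a chain of triangles. So all the constants equal one number $\kappa$, and $\varphi_B-\kappa\varphi$ is affine.

Both $\varphi_B-\psi$ and $\varphi-\psi$ are bounded. Hence $\kappa=1$ and $\varphi_B-\varphi$ is constant. Every $m$ occurs as a slope of $\varphi$, so this determines all the valuations.
\end{proof}

\begin{prop}\label{prop:mirrormap}
There is a B-field $B$ such that $H_B=H$.
\end{prop}

\begin{proof}
Start with any B-field $B_0$. For $y_a=\tau^{\eps_a}e^{z_a}$, with $\eps_a\in\R$ small and $z_a\in\Lambda_0$, consider the forms
\[
\omega+\sum\eps_a\delta_a,\qquad B_0+\sum z_a\delta_a .
\]
By Lemma \ref{lem:B}, the preceding results apply to them, with $\nu$ replaced by $\nu+\eps$.

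Fix a Floer datum for $(\cup_{C_1}\ell_0,\cup_{C_0}\ell_1)$ as in Proposition \ref{prop:cup}, with Hamiltonian supported near the fiber over $q$. It remains tame for small $\eps$, and its moduli spaces do not depend on $y$. Let $e$ be a cocycle representing the unit in the summand $CF^*(\ell_1,\ell_1)[1]$ of \eqref{eq:pq}. Write
\[
\mu^1(e)=\sum_ac_a(y)\,p_{a,1}.
\]
By the long exact sequence, this element spans the kernel of $\cup$ on $HF^0(\ell_0,\ell_1)$. By Proposition \ref{prop:kernel}, that kernel is spanned by the defining section. So we may take the section to be $\sum c_a(y)s_{a,1}$.

The weight of a strip $u$ depends on $y$ through the factor $\prod y_a^{u\cdot D_a}$. By Gromov compactness, each $c_a$ is a Laurent series which converges for all small $\eps$. It has no zeros there, by Lemma \ref{lem:val}. By (N),
\[
c_a(y)=c_a^0\,y^{k_a}\big(1+g_a(y)\big),
\]
where $c_a^0\in\Lambda^*$, $k_a$ is an integer vector, and the coefficients of $g_a$ have valuations bounded below by a positive number. The same leading term dominates for sufficiently small $\eps$. Lemma \ref{lem:val} says that $\val(c_a/c_0)=\eps_a-\eps_0+\mathrm{const}$. Therefore $y^{k_a-k_0}=y_a/y_0$.

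Write the equation of $H$ as $\sum\bar c_as_{a,1}$ with $\bar c_0=1$. By Lemma \ref{lem:val}, each $\bar c_ac_0^0/c_a^0$ is a unit of $\Lambda_0$. Set $y_0=1$. We must solve
\[
y_a=\frac{\bar c_a\,c_0^0}{c_a^0}\cdot\frac{1+g_0(y)}{1+g_a(y)},\qquad a\neq0,
\]
in units of $\Lambda_0$. The right side is a contraction of this complete metric space, so it has a fixed point. Take $z_a$ to be a logarithm of $y_a$.
\end{proof}

\section{Right arrow of main theorem: the equivalence for $H$}\label{sec:right}

From now on $B$ is any B-field with $H_B=H$.

\subsection{The $A_\infty$-embedding}
\begin{prop}\label{prop:ff}
There is a quasi-equivalence $D^bCoh(H)\to\cU$ whose composite with $\iota^*$ is isomorphic to $\cup$.
\end{prop}

\begin{proof}
The functors $\cap$ and $\iota_*$ are continuous and conservative. By the Barr--Beck theorem \cite[Theorem 4.7.3.5]{Lu}, $\operatorname{Ind}\cU$ and $QCoh(H)$ are the categories of modules over the $\Lambda$-linear monads $\cap\cup$ and $\iota_*\iota^*$. The functors $\cup$ and $\iota^*$ are the free module functors. By (A4) and Proposition \ref{prop:kernel}, these monads are algebra structures, for convolution $*$, on the same kernel $\cK=d_*\cO_H$ with the same unit. We show that such a structure is unique.

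The kernel $\cK^{*r}=d_*(\cO_H\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\cO_H)$ lies in degrees $\leq0$, while $\cK$ is a sheaf. So all mapping spaces from $\cK^{*r}$ to $\cK$ are homotopy discrete. An algebra structure on $\cK$, including its higher homotopies, is therefore determined by its unit and multiplication in the homotopy category. The map $\cK\to\cK*\cK$ given by the unit is an isomorphism on zeroth cohomology sheaves. It thus induces a bijection $\Hom(\cK*\cK,\cK)\to\Hom(\cK,\cK)$. The multiplication must be the preimage of the identity.

Hence the monads are equivalent. Pass to compact objects, and recall that $H$ is smooth.
\end{proof}

\subsection{Generation}
By (A2) and Proposition \ref{prop:ff}, the inclusion of $\cU$ has a right adjoint. It remains to show that any $X\in D^\pi FS(Y,v_0)$ satisfying
\begin{equation}\label{eq:orth}
\Hom^*(\cup\ell,X)=0\qquad\text{for all branes }\ell\subset V^\vee
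\end{equation}
is zero.

The object $X\oplus X[1]$ is the cone of an idempotent on a twisted complex, so we may assume that $X$ is a twisted complex. We may further assume that it comes from a twisted complex over finitely many objects $K_1>\dots>K_r$ of $\cD$. To see this, write $X$ as the cone of a morphism $K[k]\to X'$, where $X'$ has this form by induction. Replace $K$ by an isotopic object above all terms of $X'$, and apply Lemma \ref{lem:loc}.

For $L>K_1$, the group $\Hom^*(L,X)$ is then computed by a complex $CF^*(L,X)$. This is a sum of shifts of the $CF^*(L,K_i)$. Its differential counts polygons with first side on $L$ and all other sides on the $K_i$.

\begin{lemma}\label{lem:wrap}
Suppose that $X$ satisfies \eqref{eq:orth} and that $L>K_1$. Then for every integer $N\geq1$,
\[
\Hom^*(\phi_NL,X)\cong\Hom^*(L,X)
\]
as graded vector spaces. Here $\phi_NL$ has the grading of Lemma \ref{lem:phase} and a suitable almost complex structure.
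\end{lemma}

\begin{proof}\mbox{}
\step{Spiralling the ends}
Choose $R>R_0+1$ so that, over $|w|\geq R-1$, the branes $L$ and $K_i$ are radial and split, and the data for the $K_i$ are split with zero Hamiltonian term. Let $\Sigma$ be the closed sector spanned by the intervals of the $K_i$, and put
\[
Z=\{|w|\leq R\}\cup\Sigma .
\]
This set is star-shaped, and its interior contains every $v_0(K_i)$. The ends of $L$ avoid $\Sigma$.

Let $\chi(h)$ vanish on $\{|v_0|\leq R+1\}$, with $\chi'$ nondecreasing and equal to $N$ for large $h$. The time one flow of $\chi(h)$ takes $L$ to a bending $L^N$. Each end of $L^N$ spirals $N$ times around the origin and then continues at its original angle. The function $Nh-\chi(h)$ is constant at infinity, and its flow takes $L^N$ to $\phi_NL$. This flow commutes with that of $\chi(h)$, so the gradings agree. It therefore suffices to prove the lemma for $L^N$.

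Choose regular data for the tuples starting with $L^N$ which are split, with zero Hamiltonian term, over $\C\setminus Z$. This is possible because every polygon meets the preimage of the interior of $Z$. All chords then lie over $Z$.

The part of $L^N$ over $Z$ consists of finitely many disjoint \emph{pieces}. One is $P_0=L\cap\{|v_0|\leq R\}$. There is one more for each passage of a spiral through $\Sigma$. We sort the generators of $CF^*(L^N,X)$ by the piece on which their chords start.

\step{The filtration}
For a piece $P$, follow the corresponding spiral from $\{|w|\leq R\}$ to $v_0(P)$, and close up this path inside $Z$. Let $n_P$ be its winding number, as a function on the complement of $Z\cup v_0(L^N)$. Put $n_{P_0}=0$. The function $n_P$ jumps exactly across the portions of the spiral which precede $P$. So distinct pieces have distinct functions.

Let $u$ be a polygon contributing to the differential, with input on $P$ and output on $P'$. Its first side runs along $L^N$ from $P'$ to $P$, and the rest of $\partial u$ lies in $Z$. Both $Z$ and $\{|w|\leq R\}\cup v_0(L^N)$ are contractible. Hence, on the complement of $Z\cup v_0(L^N)$,
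\[
\deg_u=n_P-n_{P'} .
\]
By Lemma \ref{lem:deg}, $n_{P'}\leq n_P$ pointwise. Refining this partial order to a total order gives a finite filtration of $CF^*(L^N,X)$.

The graded part for $P$ counts polygons with $P'=P$. These have degree zero outside $Z$, so they lie over $Z$ by Lemma \ref{lem:deg}. In particular their first side stays in $P$.

\step{The graded parts}
We extend each piece $P$ to an object $L_P>K_1$ whose part over $Z$ is exactly $P$. For $P_0$, take $L$. Any other piece is the transport of a fiber brane $\ell$ along an arc crossing $\Sigma$. Extend this arc through $\C\setminus Z$ to a U-shaped arc $C$ with both ends in $I_L$, and take $L_P=\cup_C\ell$ with the grading of $P$.

Over $Z$, use for $L_P$ the same almost complex structure and perturbation data as for $L^N$. Extend them by split data, with fiberwise structures along $v_0(L_P)$ which admit no discs. For $P_0$ this changes $J_L$ only in the fiber direction, over $|w|>R$ and away from $v_0(L)$. So it does not change the isomorphism class of $L$.

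The same degree computation shows that all polygons for $CF^*(L_P,X)$ lie over $Z$. They are therefore exactly the polygons of the graded part for $P$, with the same signs and weights. In particular they are regular. Thus that graded part equals $CF^*(L_P,X)$. For $P\neq P_0$ it is acyclic by \eqref{eq:orth}. Only $CF^*(L,X)$ remains.
\end{proof}

\begin{prop}\label{prop:gen}
We have $\cU=D^\pi FS(Y,v_0)$.
\end{prop}

\begin{proof}
Let $X$ satisfy \eqref{eq:orth}, and let $L>K_1$. For integers $N$, the map $\phi_N$ preserves $v_0$. So $\phi_NL$ meets the $K_i$ only in the compact, $\phi_N$-invariant set $\{|v_0|\leq R\}$. The phases of $L$ and the $K_i$ are bounded on this set. By Lemma \ref{lem:phase}, the phase of $\phi_NL$ there is $2N+O(1)$, with a bound independent of $N$.

The degree of a transverse intersection point differs by at most $n+1$ from the phase of the second Lagrangian minus that of the first. For each $N$, choose sufficiently small Hamiltonian perturbations. Then $CF^*(\phi_NL,X)$ is concentrated in degrees $-2N+O(1)$. For fixed $k$ and large $N$, Lemma \ref{lem:wrap} gives
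\[
\Hom^k(L,X)\cong\Hom^k(\phi_NL,X)=0 .
\]
Every object of $FS(Y,v_0)$ is isomorphic to some $L>K_1$. Hence $X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The left arrow is the inverse of the equivalence in Proposition \ref{prop:torus}. Choose $B$ by Proposition \ref{prop:mirrormap}; in the principal case any $B$ will do, by Proposition \ref{prop:kernel}. Proposition \ref{prop:ff} gives the right arrow, its full faithfulness, and the commutativity of the diagram. Proposition \ref{prop:gen} shows that it is essentially surjective.
\end{proof}

\section{Notation}
\begin{itemize}
\item $\Gamma,\la,b$: the period data of $V$; $\psi(\xi)=\frac12\langle\xi,\la\xi\rangle$.
\item $\nu,\varphi,\Pi$: the valuations, tropicalization and corner locus of the equation of $H$.
\item $\ell_k,t_x$: the branes in $V^\vee$ mirror to $\cL^k$ and $\cO_x$.
\item $h,\phi_t,\Phi$: the Hamiltonian \eqref{eq:h}, its flow, and the monodromy.
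\item $\cD$: the directed category which localizes to $FS(Y,v_0)$.
\item $\cU,\cK$: the subcategory split-generated by U-shaped branes, and the kernel of $\cap\cup$.
\end{itemize}

\end{document}
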